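\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\boldsymbol{\alpha}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Lindel\"of Bounds for $\sum a_n e(n\alpha)n^{-s}$ for Random $\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary fixed sequence $(a_n)$ bounded in mean square, we prove that the Dirichlet series $\sum a_ne(n\alpha)n^{-s}$ satisfies the Lindel\"of hypothesis in the half-plane $\Re s>\frac{23}{24}$ for Lebesgue-almost all $\alpha$. In fact, it grows there at most like a power of $\log t$. For the periodic zeta function we also find the maximal order on the line $\Re s=1$, which is $\kappa\log\log\log t$. Likewise, the largest character sum modulo a prime $q$ over a generic interval $(\alpha q,\beta q]$ is asymptotic to $\kappa^*\sqrt q\log\log\log q$. The bounds that follow from the work of Montgomery and Vaughan have a double logarithm.

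We split the $\alpha$-integration into cosets of a subgroup of prime order. On each coset the problem reduces to sums involving neither $\alpha$ nor $(a_n)$, which we estimate using bilinear forms and the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

For $\alpha\in(0,1)$ and $s=\sigma+it$, the \emph{periodic zeta function} and the \emph{Hurwitz zeta function} are the continuations of
\[
 F(s;\alpha):=\sum_{n\ge1}\frac{e(n\alpha)}{n^s},\qquad
 \zeta(s,\alpha):=\sum_{n\ge0}\frac1{(n+\alpha)^s}.
\]
Both are special cases of the Lerch zeta function, and they are linked by Hurwitz's formula \cite[Theorem~12.6]{Apostol}
\begin{equation}\label{hurwitz}
 \zeta(1-s,\alpha)=\frac{\Gamma(s)}{(2\pi)^s}
 \Big(e^{-\pi is/2}F(s;\alpha)+e^{\pi is/2}F(s;-\alpha)\Big).
\end{equation}
Garunk\v{s}tis and Steuding~\cite{GarSt} asked whether Lerch zeta functions satisfy the \emph{Lindel\"of hypothesis}, that is, whether they are $O(|t|^{\max(0,1/2-\sigma)+\eps})$ on every vertical line. On the critical line, Steuding and Tongsomporn~\cite{ST} obtained the exponent $\frac{13}{84}$. Near the edge of the critical strip, Vinogradov's method gives an exponent of order $(1-\sigma)^{3/2}$ (see Ford~\cite{Ford} for the Hurwitz case), which is small but positive.

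For rational $\alpha$ both functions are combinations of Dirichlet $L$-functions, and here the situation has recently changed. The main theorem of the preprint~\cite{OpenAI}, which is accompanied by a formal verification, includes the following statement:
\begin{equation}\label{zerofree}
 L(s,\chi)\ne0\quad\text{for }\sigma>\theta\text{ and all Dirichlet characters }\chi,
 \qquad\text{where }\theta=\tfrac78.
\end{equation}
Slightly smaller values of $\theta$ are given in~\cite{Liu,XS}. By Littlewood's argument, \eqref{zerofree} gives the Lindel\"of bound for $F(s;\alpha)$ when $\sigma>\theta$ and $\alpha$ is rational. For irrational $\alpha$, expanding $e(n\alpha)$, $n\le x$, into multiplicative characters typically costs a factor $x^{1/4}$. This classical route leads only to $\sigma>\theta+\frac14$, so it gives nothing unless $\theta<\frac34$.

A second approach ignores $L$-functions and uses only that $n^{it}$ is multiplicative. Montgomery and Vaughan~\cite{MV77} proved that $\sum_{n\le x}f(n)e(n\alpha)\ll x/\log x$ on minor arcs for every multiplicative $f$ with $|f|\le1$. For almost all $\alpha<\beta$ and primitive $\chi$ modulo a large $q$, this gives
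\begin{equation}\label{old}
 F(1+it;\alpha)\ll\log\log|t|,\qquad
 \sum_{\alpha q<n\le\beta q}\chi(n)\ll\sqrt q\log\log q.
\end{equation}
Their estimate and its logarithmic version were refined by de la Bret\`eche and Granville~\cite{BG}, Granville and Lamzouri~\cite{GL}, Gou~\cite{Gou}, and Robles~\cite{Robles}. However, a bound valid for all multiplicative $f$ cannot save more than a logarithm, since one may have $f(p)=e(-p\alpha)$. Also, by Paley~\cite{Paley}, the second bound in~\eqref{old} cannot be improved uniformly over all intervals; see~\cite{GS} for more on this.

There is also a metric theory. It goes back to Helson~\cite{Helson} that a general Dirichlet series becomes well behaved in the critical strip after almost every completely multiplicative twist; see also~\cite{HLS}. There one has an independent random variable at each prime. Here we show that the single parameter $\alpha$ is enough in a smaller strip.

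\begin{theorem}\label{thm_strip}
Let $a=(a_n)_{n\ge1}$ be a fixed complex sequence with $\sum_{n\le x}|a_n|^2\ll_\eps x^{1+\eps}$ for all $\eps>0$. Then for Lebesgue-almost all $\alpha$ and every $\eps>0$,
\begin{equation}\label{main_sum}
 \sum_{n\le x}a_n\chi(n)n^{it}e(n\alpha)\ll_{a,\alpha,\eps}
 x^{\frac{23}{24}+\eps}\sqrt{\log\big(q(|t|+3)\big)},
\end{equation}
uniformly in $x\ge1$, $t\in\R$, $q\ge1$, and characters $\chi$ modulo $q$. Consequently, the series $F_a(s;\alpha):=\sum_{n\ge1}a_ne(n\alpha)n^{-s}$ converges for $\sigma>\frac{23}{24}$, and for fixed $\sigma\in(\frac{23}{24},1]$,
\begin{equation}\label{main_series}
 F_a(\sigma+it;\alpha)\ll(\log|t|)^{12(1-\sigma)+\eps}\qquad(|t|\ge3).
\end{equation}
If $\frac{23}{24}+\eps$ in~\eqref{main_sum} is replaced by a fixed $\lambda\in(\frac{23}{24},1)$, then the exceptional set of $\alpha$ has Hausdorff dimension at most $\frac{35}{12}-2\lambda<1$.
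\end{theorem}

No functional equation or Euler product is assumed. For example, the theorem covers the additive twists of $\zeta(s)^k$, in a strip that does not depend on $k$. It also answers the question of Garunk\v{s}tis and Steuding in the following cases.

\begin{corollary}\label{cor_lerch}
For almost all $\alpha\in(0,1)$, every rational $c\in(0,1]$, and $|t|\ge3$, one has
\begin{align*}
 \sum_{n\ge0}\frac{e(n\alpha)}{(n+c)^{\sigma+it}}&\ll(\log|t|)^{12(1-\sigma)+\eps}
 &&\text{for fixed }\sigma\in(\tfrac{23}{24},1],\\
 \zeta(\sigma+it,\alpha)&\ll|t|^{\frac12-\sigma}(\log|t|)^{12\sigma+\eps}
 &&\text{for fixed }\sigma\in[0,\tfrac1{24}).
\end{align*}
\end{corollary}

On the line $\sigma=1$ we can replace both bounds in~\eqref{old} by asymptotic formulas. Let $\cU$ be the set of completely multiplicative functions of modulus one. If $\Phi$ is a linear combination of $e(\pm x_1),\dots,e(\pm x_d)$, put
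\[
 \kappa(\Phi):=\sup_{f\in\cU}\int_{[0,1]^d}\Big|\sum_{m\ge1}\frac{f(m)}m\Phi(m\bx)\Big|\,d\bx,
\]
where the series converges in $L^2$. We set $\kappa:=\kappa(e(x_1))$ and $\kappa^*:=\frac1\pi\max_\pm\kappa(\Phi_\pm)$, with
\[
 \Phi_+(\bx):=\sin2\pi x_2-\sin2\pi x_1,\qquad
 \Phi_-(\bx):=\cos2\pi x_1-\cos2\pi x_2.
\]
An $L^1$ norm lies between the modulus of any Fourier coefficient and the $L^2$ norm, so $1\le\kappa\le\pi/\sqrt6$ and $1/(2\pi)\le\kappa^*\le1/\sqrt6$.

\begin{theorem}\label{thm_line}
Let $a$ be fixed with $|a_n|\le1$. For almost all $\alpha$ and $|t|\ge100$,
\[
 |F_a(1+it;\alpha)|\le\frac\pi{\sqrt6}\log\log\log|t|+O_{a,\alpha}(1).
\]
For the periodic zeta function and almost all $\alpha$,
\[
 \max_{T\le t\le2T}|F(1+it;\alpha)|\sim\kappa\log\log\log T\qquad(T\to\infty).
\]
\end{theorem}

\begin{theorem}\label{thm_char}
For almost all $(\alpha,\beta)$ with $0<\alpha<\beta<1$, as $q\to\infty$ through the primes,
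\[
 \max_{\substack{\chi\bmod q\\ \chi\ne\chi_0}}\Big|\sum_{\alpha q<n\le\beta q}\chi(n)\Big|
 \sim\kappa^*\sqrt q\,\log\log\log q.
\]
\end{theorem}

The only non-classical input in the proofs is~\eqref{zerofree}. The exponent $\frac{23}{24}$ arises as $(2+\theta)/3$, and our proof gives this exponent for any admissible $\theta\ge\frac34$. If one allows a factor $(q(|t|+3))^\eps$ in~\eqref{main_sum}, it does so for any admissible $\theta\ge\frac12$; see the end of Section~\ref{sec_large}. A proof of the Riemann hypothesis has very recently been announced (see~\cite{Pintz}), and we do not use it. With $\theta=\frac12$ for all Dirichlet $L$-functions, the classical route would give the Lindel\"of bound for $F(s;\alpha)$ in the wider range $\sigma>\frac34$. That route does not apply to general coefficients, for which our method would give $\sigma>\frac56$.

We do not prove the full Lindel\"of hypothesis for any Lerch zeta function, and we obtain nothing for $\zeta(s,\alpha)$ near $\sigma=1$. In the generality of Theorem~\ref{thm_strip}, the exponent in~\eqref{main_sum} cannot be taken below $\frac34$. Indeed, let $a_n=N^{1/4}$ for $N<n\le N+\sqrt N/10$, $N=2^j$, and $a_n=0$ otherwise. For any $\alpha\in[0,1]$ and $t=-2\pi\alpha N$, the function $n^{it}e(n\alpha)$ is nearly constant on this block, so the block contributes $\gg N^{3/4}$.

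\subsection*{Plan of the paper}
Section~2 describes the argument informally, and Section~3 contains four lemmas. The theorems are deduced in Sections~4 and~5 from two maximal inequalities, whose proofs are postponed to Sections~6 and~7.

\subsection*{Notation}
As usual, $e(x):=e^{2\pi ix}$. The letter $p$ denotes a prime, $P^+(n)$ is the largest prime factor of $n$, and $P^+(1)=1$. A dyadic variable runs over powers of $2$. Implied constants may depend on $\eps$, whose value is not the same at each occurrence.

Let $\cF$ be the set of completely multiplicative functions with $|f|\le1$. For $L\ge2$, let $\cF(L)\subset\cF$ consist of the functions $\chi(n)n^{it}$, where $\chi$ is a character modulo $q$ and $\log(q(|t|+3))\le L$. For $\cG\subset\cF$, put
\[
 S_N(\alpha;a,\cG):=\sup_{f\in\cG}\,\max_{x\le N}\Big|\sum_{n\le x}a_nf(n)e(n\alpha)\Big|.
\]
Suprema of this kind are taken over equicontinuous families, so they are continuous in $\alpha$.

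\section{Proof outline}

In this section we take $|a_n|\le1$ and suppress factors $N^\eps$.

\subsection*{Reduction to a maximal inequality}
By the Borel--Cantelli lemma, \eqref{main_sum} follows from
\begin{equation}\label{goal}
 \int_0^1\sup_{f\in\cF(L)}\Big|\sum_{n\le N}a_nf(n)e(n\alpha)\Big|^2d\alpha\ll N^{2-\frac1{12}}L.
\end{equation}
For a single $f$ the integral is at most $N$. But $q$ and $t$ can be exponentially large in a power of $N$, so we cannot sum over $f$. We have to allow each $\alpha$ to choose its own $f$.

\subsection*{Splitting into cosets}
Fix a prime $\ell$, and consider together the points $\alpha+j/\ell$, $0\le j<\ell$, with their functions $f_j$. If many of the corresponding sums are large, then many of the vectors $\big(f_j(n)e(n\alpha+nj/\ell)\big)_n$ correlate with one fixed vector, and hence with each other. This is the principle behind the large value method of Hal\'asz and Tur\'an~\cite{HT} and Montgomery~\cite{Mont}. The correlations are
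\begin{equation}\label{corr}
 \sum_{n\le N}f_i(n)\overline{f_j(n)}\,e\Big(\frac{(i-j)n}\ell\Big),
\end{equation}
and both $\alpha$ and $a_n$ have disappeared. Passing to multiplicative characters now costs only $\ell^{1/2}$, and $\ell$ is at our disposal. The left side of~\eqref{goal} is then roughly at most $N(N/\ell+\ell^{1/2}N^\theta)$, and we choose $\ell\approx N^{2(1-\theta)/3}=N^{1/12}$.

\subsection*{Two kinds of integers}
The half-plane~\eqref{zerofree} gives a logarithmic dependence on $q$ and $t$ for sums over primes, but not for sums over integers. We therefore apply the above to the integers with a prime factor larger than $N^{2/3}$. Each remaining integer is a product of two factors of size at most $N^{2/3}$. For those, \eqref{corr} is replaced by a bilinear form, which is small for all $f_i,f_j\in\cF$.

\subsection*{The line $\sigma=1$}
By~\eqref{main_sum}, the series may be truncated at a power of $\log t$. The main contribution then comes from $n=mp$ with $m$ bounded, and it has size $\sum1/p$ over $p\le(\log t)^{O(1)}$. On the other hand, the values $p^{it}$ can be prescribed for $p\le(\log t)^{1/3}$. The sum of $1/p$ between these two ranges is bounded, which is why the upper and lower bounds match.

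\section{Auxiliary lemmas}

The first lemma carries out the splitting into cosets. Its proof uses Bombieri's form~\cite{Bombieri} of the Hal\'asz--Montgomery inequality.

\begin{lemma}\label{lem_coset}
Let $\Omega$ be a finite set of pairs of positive integers, and let $w:\Omega\to(0,\infty)$ satisfy $\sum_\Omega w\le D$. Let $\cG\subset\cF$ and let $\ell\ge2$ be an integer. Suppose that
\[
 \Big|\sum_{(m,k)\in\Omega}w(m,k)f(mk)\overline{g(mk)}\,e\Big(\frac{hmk}\ell\Big)\Big|\le E
 \qquad\text{for all }f,g\in\cG\text{ and }\ell\nmid h.
\]
Then, for arbitrary complex numbers $c(m,k)$,
\[
 \int_0^1\sup_{f\in\cG}\Big|\sum_{(m,k)\in\Omega}c(m,k)f(mk)e(mk\alpha)\Big|^2d\alpha
 \le\Big(\frac D\ell+E\Big)\sum_{(m,k)\in\Omega}\frac{|c(m,k)|^2}{w(m,k)}.
\]
\end{lemma}

\begin{proof}
Denote the sum inside the integral by $S(f,\alpha)$. Fix $\alpha$ and $f_0,\dots,f_{\ell-1}\in\cG$, and define vectors in $\mathbb C^\Omega$ by
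\[
 u:=\frac c{\sqrt w},\qquad
 v_j(m,k):=\sqrt{w(m,k)}\;\overline{f_j(mk)\,e\big(mk(\alpha+j/\ell)\big)}.
\]
Then $\langle u,v_j\rangle=S(f_j,\alpha+j/\ell)$. Moreover, $\|v_j\|^2\le D$, and $|\langle v_i,v_j\rangle|\le E$ for $i\ne j$. The norm of the Hermitian matrix $(\langle v_i,v_j\rangle)$ is at most its largest absolute row sum, so
\[
 \sum_{0\le j<\ell}|S(f_j,\alpha+j/\ell)|^2\le(D+\ell E)\|u\|^2.
\]
Take the supremum over each $f_j$ separately and integrate over $\alpha\in[0,1]$. By periodicity, the $\ell$ integrals on the left are equal.
\end{proof}

Next is the usual Rademacher--Menshov argument.

\begin{lemma}\label{lem_RM}
Let $N\ge2$, $\mathcal N\subset[1,N]\cap\Z$, and $\cG\subset\cF$. Suppose that
\[
 \int_0^1\sup_{f\in\cG}\Big|\sum_na_nf(n)e(n\alpha)\Big|^2d\alpha\le\Delta\sum_n|a_n|^2
\]
for every $a$ supported on $\mathcal N$. Then $\int_0^1S_N(\alpha;a,\cG)^2d\alpha\ll\Delta(\log N)^2\sum_n|a_n|^2$ for every such $a$.
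\end{lemma}

\begin{proof}
Consider the intervals $I=(b2^i,(b+1)2^i]$ with integers $b,i\ge0$ and $2^i\le N$. For an integer $x\le N$, the interval $(0,x]$ is a disjoint union of $O(\log N)$ of them. Hence
\[
 S_N(\alpha;a,\cG)^2\ll\log N\sum_I\sup_{f\in\cG}\Big|\sum_{n\in I}a_nf(n)e(n\alpha)\Big|^2.
\]
Apply the hypothesis to each $I$, and note that every $n$ lies in $O(\log N)$ intervals.
\end{proof}

The zero-free half-plane enters through the following standard estimate.

\begin{lemma}\label{lem_primes}
For a non-principal character $\chi$ modulo $q$, $t\in\R$, and $x\ge2$,
\[
 \sum_{p\le x}\chi(p)p^{it}\log p\ll x^{\theta+\eps}\log\big(q(|t|+3)\big).
\]
\end{lemma}

\begin{proof}
The primes dividing $q$ contribute at most $\log q$, so we may assume that $\chi$ is primitive. For $\frac12\le\Re z\le2$,
\[
 \frac{L'}L(z,\chi)=\sum_{|\Im\rho-\Im z|\le1}\frac1{z-\rho}+O\big(\log(q(|\Im z|+3))\big),
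\]
where the sum is over $O(\log(q(|\Im z|+3)))$ non-trivial zeros; see~\cite[Chapters~10 and~12]{MVbook}. By~\eqref{zerofree}, the right side is $\ll\log(q(|\Im z|+3))$ for $\Re z\ge\theta+\eps$. With $b=1+1/\log x$, Perron's formula gives
\[
 \sum_{n\le x}\Lambda(n)\chi(n)n^{it}
 =-\frac1{2\pi i}\int_{b-ix}^{b+ix}\frac{L'}L(z-it,\chi)\frac{x^z}z\,dz+O\big((\log x)^2\big).
\]
We move the contour to $\Re z=\theta+\eps$ without meeting a pole. The three new segments contribute $\ll x^{\theta+2\eps}\log(q(|t|+3))$. The higher prime powers contribute $O(x^{1/2})$.
\end{proof}

For large $T$, let $\cG_T$ denote one of the following three families:
\begin{itemize}
\item the functions $n^{-it}$ with $T\le t\le2T$;
\item the even non-principal characters modulo $T$, where $T$ is prime;
\item the odd characters modulo $T$, where $T$ is prime.
\end{itemize}
In each case $\cG_T\subset\cF(2\log T)$. We need an effective form of Kronecker's theorem, which we prove with Fej\'er kernels in the manner of Bohr and Jessen~\cite{BJ}.

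\begin{lemma}\label{lem_kron}
Let $0<\eta<1$, let $T$ be sufficiently large in terms of $\eta$, and put $y=(2\log T)^{1/3}$. For every $g\in\cU$ there is $f\in\cG_T$ with $|f(p)-g(p)|\le\eta$ for all $p\le y$.
\end{lemma}

\begin{proof}
Let $r=\pi(y)$ and $H=\lceil4y/\eta^2\rceil$. For unimodular variables $(z_p)_{p\le y}$, consider
\[
 W:=\Big(\eta^2-\sum_{p\le y}|z_p-g(p)|^2\Big)
 \prod_{p\le y}\Big|\sum_{0\le j<H}\big(z_p\overline{g(p)}\big)^j\Big|^2.
\]
This is a Laurent polynomial with all exponents in $[-H,H]$. Since $(1-z)\sum_{j<H}z^j=1-z^H$, its constant term is $\eta^2H^r-2rH^{r-1}\ge\eta^2/2$. The absolute values of its coefficients sum to at most $(1+4r)H^{2r}=T^{o(1)}$.

Substitute $z_p=f(p)$. A non-constant monomial becomes $f(u)\overline{f(v)}$, with distinct positive integers $u,v\le4^{yH}=T^{o(1)}$. Its mean over the first family is $\ll(T|\log(u/v)|)^{-1}\le T^{-1+o(1)}$. For the other two families, $u\not\equiv\pm v\pmod T$, so the sum over all characters of a given parity vanishes, and the mean over $\cG_T$ is $O(1/T)$. Thus $W$ has positive mean over $\cG_T$, and any $f$ with $W>0$ has the required property.
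\end{proof}

\section{Proof for $\sigma>\frac{23}{24}$}\label{sec_strip}

Here we deduce Theorem~\ref{thm_strip} and Corollary~\ref{cor_lerch} from Propositions~\ref{prop_small} and~\ref{prop_large}.

\subsection*{The exceptional set}
Write $S_{N,L}(\alpha):=S_N(\alpha;a,\cF(L))$. We separate the $n\le N$ according to whether $P^+(n)\le N^{2/3}$, and apply the two propositions with $\theta=\frac78$. This gives
\begin{equation}\label{L2}
 \int_0^1S_{N,L}(\alpha)^2d\alpha\ll N^{\frac{11}{12}+\eps}L\sum_{n\le N}|a_n|^2
 \ll_aN^{\frac{23}{12}+2\eps}L.
\end{equation}
Since $S_{N,L}$ includes a maximum over $x$, partial summation shows that
\begin{equation}\label{stable}
 S_{N,L}(\alpha)\le(1+2\pi)S_{N,L}(\alpha')\qquad\text{if }|\alpha-\alpha'|\le1/N.
\end{equation}

Fix $\lambda\in(\frac{23}{24},1)$. For dyadic $N\ge2$, let $\mathcal E_N$ be the set of $\alpha\in[0,1]$ such that $S_{N,L}(\alpha)>N^\lambda L^{1/2}$ for some dyadic $L\in[2,N]$. By~\eqref{L2} and~\eqref{stable}, the number of intervals $[j/N,(j+1)/N]$ that meet $\mathcal E_N$ is
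\[
 \ll_aN^{\frac{35}{12}-2\lambda+\eps}.
\]
Hence the set $\mathcal E(\lambda)$ of points lying in infinitely many $\mathcal E_N$ has Hausdorff dimension at most $\frac{35}{12}-2\lambda<1$. In particular, it has measure zero.

Let $\alpha\in[0,1]\setminus\mathcal E(\lambda)$. Then $S_{N,L}(\alpha)\ll_{a,\alpha,\lambda}N^\lambda L^{1/2}$ for all dyadic $2\le L\le N$. The same holds for $L>N$, by the trivial bound $S_{N,L}\ll_aN^{1+\eps}$. Rounding $x$ and $L$ up to dyadic values, we obtain
\begin{equation}\label{pointwise}
 \sum_{n\le x}a_nf(n)e(n\alpha)\ll_{a,\alpha,\lambda}x^\lambda L^{1/2}
 \qquad\big(x\ge1,\ L\ge2,\ f\in\cF(L)\big).
\end{equation}
This proves the statement on Hausdorff dimension. Letting $\lambda$ tend to $\frac{23}{24}$ along a sequence gives~\eqref{main_sum}.

\subsection*{The Dirichlet series}
Let $\frac{23}{24}<\lambda<\sigma\le1$, $L=2\log(|t|+3)$, and $X=L^{12}$. By~\eqref{pointwise} with $f(n)=n^{-it}$ and partial summation, the series $F_a(\sigma+it;\alpha)$ converges, and the terms with $n>X$ contribute
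\[
 \ll X^{\lambda-\sigma}L^{1/2}=L^{12(1-\sigma)+12(\lambda-\frac{23}{24})}.
\]
The terms with $n\le X$ contribute $\ll X^{1-\sigma+\eps}$ trivially. Taking $\lambda$ close to $\frac{23}{24}$ proves~\eqref{main_series}, and with it Theorem~\ref{thm_strip}.

For Corollary~\ref{cor_lerch}, write $c=b/r$ with $1\le b\le r$, and let $a$ be the indicator function of the class $b$ modulo $r$. Then
\[
 \sum_{n\ge0}\frac{e(n\alpha)}{(n+c)^s}=r^se(-b\alpha/r)F_a(s;\alpha/r),
\]
so the first bound follows from~\eqref{main_series}, as there are countably many $c$. The second follows from~\eqref{hurwitz}, Stirling's formula, and~\eqref{main_series} for $F(s;\pm\alpha)$.

\section{Proof for $\sigma=1$}\label{sec_line}

We now turn to Theorems~\ref{thm_line} and~\ref{thm_char}.

\subsection*{Reduction to a sum over primes}
The decomposition by the largest prime factor used below follows Montgomery and Vaughan~\cite{MV77}. That large values of multiplicative exponential sums on minor arcs come from $n=mp$ with $m$ bounded was shown by Granville and Lamzouri~\cite{GL}. We need a metric version with arbitrary coefficients.

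\begin{proposition}\label{prop_reduction}
Let $a$ be fixed with $|a_n|\le1$. For almost all $\alpha$, the following holds for all $L\ge100$, $f\in\cF(L)$, and integers $M\ge1$. The sum $Z:=\sum_{n\ge1}a_nf(n)e(n\alpha)/n$ satisfies
\begin{equation}\label{upper}
 |Z|\le\frac\pi{\sqrt6}\log\log L+O_{a,\alpha}(1),
\end{equation}
and, with $y=L^{1/3}$,
\begin{equation}\label{reduction}
 Z=\sum_{p\le y}\frac{f(p)}p\sum_{m\le M}\frac{a_{mp}f(m)e(mp\alpha)}m
 +O\Big(\frac{\log\log L}{\sqrt M}\Big)+O_{a,\alpha,M}(1).
\end{equation}
\end{proposition}

\begin{proof}
Terms $O(1)$ may depend on $a$ and $\alpha$.

\medskip
\textit{Step 1. Truncation.}
Put $X=L^{24}$. By~\eqref{pointwise} with $\lambda=\frac{47}{48}$, the terms with $n>X$ contribute $\ll X^{-1/48}L^{1/2}=1$.

\medskip
\textit{Step 2. Integers without a large prime factor.}
For dyadic $P\ge2$, write $p\sim P$ for $P/2<p\le P$. Let $\mathcal A$ be the set of integers $mp$ with $p\sim P$ and $m\le P/2$ for some such $P$. This representation is unique, because $m<p$.

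If $n\notin\mathcal A$, then $P^+(n)<\sqrt{2n}$, which is at most $N^{2/3}$ when $n\le N$ and $N\ge8$. So Proposition~\ref{prop_small} applies to $a'_n:=a_n\mathbf 1_{n\notin\mathcal A}$ and gives
\[
 \int_0^1S_N(\alpha;a',\cF)^2d\alpha\ll N^{\frac{11}6+\eps}.
\]
By the Borel--Cantelli lemma over dyadic $N$, we have $S_N(\alpha;a',\cF)\ll_{a,\alpha}N^{23/24}$ for almost all $\alpha$. By partial summation, the $n\le X$ outside $\mathcal A$ contribute $O(1)$ to $Z$.

\medskip
\textit{Step 3. Separating the variables.}
For $p\sim P$, the remaining range of $m$ is $m\le\min(P/2,X/p)$. We shorten it to $m\le M_P:=\min(P/2,X/P)$. This removes only terms with $\sqrt{X/2}<p\le X$ and $X/P<m\le2X/P$, which contribute $O(1)$ by Mertens' theorem. Thus
\begin{equation}\label{blocks}
 Z=\sum_{\substack{2\le P\le X\\ P\text{ dyadic}}}\ \sum_{p\sim P}\frac{f(p)}p
 \sum_{m\le M_P}\frac{a_{mp}f(m)e(mp\alpha)}m+O(1).
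\end{equation}

\medskip
\textit{Step 4. A bound for each block.}
Let $s_P:=\sum_{p\sim P}1/p\le1$ and
\[
 E_P(\alpha):=\sum_{\substack{m,m'\le P/2\\ m\ne m'}}\frac1{mm'}
 \Big|\sum_{p\sim P}\frac{a_{mp}\overline{a_{m'p}}}p\,e\big((m-m')p\alpha\big)\Big|.
\]
Note that $E_P$ does not involve $f$. Parseval's identity gives $\int_0^1E_P\,d\alpha\ll P^{-1/2}(\log P)^2$, so $\sum_PE_P(\alpha)^{1/2}<\infty$ for almost all $\alpha$. For any set $I$ of integers in $[1,P/2]$, we apply the Cauchy--Schwarz inequality and expand the square to get
\begin{equation}\label{oneblock}
\begin{split}
 \sum_{p\sim P}\frac1p\Big|\sum_{m\in I}\frac{a_{mp}f(m)e(mp\alpha)}m\Big|
 &\le s_P^{1/2}\Big(s_P\sum_{m\in I}\frac1{m^2}+E_P(\alpha)\Big)^{1/2}\\
 &\le s_P\Big(\sum_{m\in I}\frac1{m^2}\Big)^{1/2}+E_P(\alpha)^{1/2}.
\end{split}
\end{equation}
Also, $\sum_{P\le X}s_P\le\log\log L+O(1)$. Taking $I=[1,M_P]$ in~\eqref{oneblock} proves~\eqref{upper}.

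Taking $I=(M,M_P]$ shows that the terms of~\eqref{blocks} with $m>M$ contribute at most $M^{-1/2}\log\log L+O(1)$. Among the terms with $m\le M$, those with $p<2M$ or $y<p\le X$ contribute $O_M(1)$. Finally, if $2M\le p\le y$, then $M_P\ge M$. This proves~\eqref{reduction}.
\end{proof}

\subsection*{Evaluating the maximum}
Let $\Phi$ be a linear combination of $e(\pm x_1),\dots,e(\pm x_d)$. We claim that for almost all $\ba\in[0,1]^d$ and each of the three families $\cG_T$,
\begin{equation}\label{max}
 \max_{f\in\cG_T}\Big|\sum_{n\ge1}\frac{f(n)}n\Phi(n\ba)\Big|
 =\big(\kappa(\Phi)+o(1)\big)\log\log\log T.
\end{equation}
Constants may now depend on $\Phi$. Put $L=2\log T$, $y=L^{1/3}$, and $V=\log\log y$, so that $V=\log\log\log T+O(1)$. Fix $M$, and let
\[
 G_{f,M}(\bx):=\sum_{m\le M}\frac{f(m)}m\Phi(m\bx).
\]
We apply~\eqref{reduction} with $a_n=1$ at the points $\pm\alpha_1,\dots,\pm\alpha_d$. For almost all $\ba$, uniformly in $f\in\cG_T$,
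\begin{equation}\label{vector}
 \sum_{n\ge1}\frac{f(n)}n\Phi(n\ba)
 =\sum_{p\le y}\frac{f(p)}pG_{f,M}(p\ba)+O\big(VM^{-1/2}\big)+O_{\ba,M}(1).
\end{equation}

By Weyl's metric theorem, $(p\ba)_p$ is uniformly distributed modulo $\Z^d$ for almost all $\ba$. For fixed $M$, the functions $|G_{f,M}|$, $f\in\cF$, are uniformly bounded and equicontinuous. Partial summation therefore gives, uniformly in $f\in\cF$,
\begin{equation}\label{equid}
 \sum_{p\le y}\frac{|G_{f,M}(p\ba)|}p=\big(\|G_{f,M}\|_1+o(1)\big)V.
\end{equation}
Since the functions $\Phi(m\bx)$ are orthogonal, the terms with $m>M$ have $L^2$ norm $O(M^{-1/2})$, and so
\begin{equation}\label{kappaM}
 \sup_{f\in\cU}\|G_{f,M}\|_1=\kappa(\Phi)+O(M^{-1/2}).
\end{equation}
When $T>M$, each $f\in\cG_T$ agrees on $[1,M]$ with a member of $\cU$. Hence \eqref{vector}--\eqref{kappaM} give the upper bound in~\eqref{max}, on letting $T\to\infty$ and then $M\to\infty$.

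For the lower bound, choose $g\in\cU$ with $\|G_{g,M}\|_1\ge\kappa(\Phi)-O(M^{-1/2})$. The values $g(p)$ with $p>M$ do not affect $G_{g,M}$, so we may choose them to satisfy
\[
 g(p)G_{g,M}(p\ba)=|G_{g,M}(p\ba)|.
\]
Fix $\eta\in(0,1)$, and take $f\in\cG_T$ from Lemma~\ref{lem_kron}. Once $y\ge M$, we have $f(m)=g(m)+O_M(\eta)$ for $m\le M$, and therefore
\[
 \sum_{p\le y}\frac{f(p)}pG_{f,M}(p\ba)=\sum_{p\le y}\frac{|G_{g,M}(p\ba)|}p+O_M(\eta V+1).
\]
We insert this and~\eqref{equid} into~\eqref{vector}, and let $T\to\infty$, $\eta\to0$, $M\to\infty$ in this order. This proves~\eqref{max}.

\subsection*{Conclusion}
Theorem~\ref{thm_line} follows from~\eqref{upper} with $L=100\log|t|$, and from~\eqref{max} with $\Phi=e(x_1)$ and the first family.

For Theorem~\ref{thm_char}, let $\alpha<\beta$ be irrational and put $\ba=(\alpha,\beta)$. A non-principal character modulo the prime $q$ is primitive, so its Gauss sum satisfies $|\tau(\chi)|=\sqrt q$. P\'olya's Fourier expansion \cite[Section~9.4]{MVbook} gives
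\[
 \sum_{\alpha q<n\le\beta q}\chi(n)=\frac{\tau(\chi)}{2\pi i}\lim_{K\to\infty}
 \sum_{1\le|n|\le K}\frac{\overline\chi(n)}n\big(e(-n\alpha)-e(-n\beta)\big).
\]
Pairing $n$ with $-n$, we find that
\[
 \Big|\sum_{\alpha q<n\le\beta q}\chi(n)\Big|
 =\frac{\sqrt q}\pi\Big|\sum_{n\ge1}\frac{\overline\chi(n)}n\Phi_\pm(n\ba)\Big|
 \qquad\text{if }\chi(-1)=\pm1.
\]
It remains to apply~\eqref{max} to $\Phi_+$ with the even characters, and to $\Phi_-$ with the odd ones.

\section{Maximal inequality for small prime factors}\label{sec_small}

The first of our two inequalities uses no information on $L$-functions, and the supremum in it runs over all of $\cF$.

\begin{proposition}\label{prop_small}
Let $N\ge2$, and suppose that $a_n=0$ whenever $n\le N$ and $P^+(n)>N^{2/3}$. Then
\[
 \int_0^1S_N(\alpha;a,\cF)^2d\alpha\ll N^{\frac56+\eps}\sum_{n\le N}|a_n|^2.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_RM}, it suffices to treat the complete sum over $n\le N$.

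Every $n\le N$ with $P^+(n)\le N^{2/3}$ can be written as $mk$ with $m,k\le N^{2/3}$. This is clear if $n\le N^{2/3}$. Otherwise, take $m=P^+(n)$ if this exceeds $N^{1/3}$. If it does not, multiply prime factors of $n$ until their product $m$ first exceeds $N^{1/3}$. Fix one such factorization for each $n$. At the cost of a power of $\log N$, we may restrict to those $n$ with $M/2<m\le M$, for one dyadic $M\le2N^{2/3}$. Then $k\le K:=\min(N^{2/3},2N/M)$.

We apply Lemma~\ref{lem_coset} with
\[
 \Omega=\{(m,k):m\le M,\ k\le K\},\qquad w=1,\qquad D=2N,\qquad\cG=\cF,
\]
and a prime $\ell\in(\sqrt N,2\sqrt N]$. We set $c(m,k)=a_{mk}$ for the chosen factorizations with $M/2<m\le M$, and $c(m,k)=0$ otherwise.

To find $E$, we use Vinogradov's bilinear estimate. Let $u=f\overline g$ with $f,g\in\cF$, and let $\ell\nmid h$. Put
\[
 A_r:=\sum_{\substack{m\le M\\ m\equiv r\ (\ell)}}u(m),\qquad
 B_{r'}:=\sum_{\substack{k\le K\\ k\equiv r'\ (\ell)}}u(k).
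\]
Then $\sum_r|A_r|^2\le M(1+M/\ell)$, and similarly for $B$. The matrix $(e(hrr'/\ell))_{r,r'\bmod\ell}$ has norm $\sqrt\ell$. Since $u$ is completely multiplicative,
\begin{align*}
 \Big|\sum_{(m,k)\in\Omega}u(mk)e\Big(\frac{hmk}\ell\Big)\Big|
 &=\Big|\sum_{r,r'\bmod\ell}A_rB_{r'}e\Big(\frac{hrr'}\ell\Big)\Big|\\
 &\le(MK)^{1/2}\Big(\ell+M+K+\frac{MK}\ell\Big)^{1/2}\ll N^{5/6}.
\end{align*}
Thus $D/\ell+E\ll N^{5/6}$, as required.
\end{proof}

\section{Maximal inequality for a large prime factor}\label{sec_large}

In this section $\theta\in[\frac12,1)$ is any number such that no Dirichlet $L$-function vanishes for $\sigma>\theta$.

\begin{proposition}\label{prop_large}
Let $N,L\ge2$, and suppose that $a_n=0$ whenever $n\le N$ and $P^+(n)\le N^{2/3}$. Then
\[
 \int_0^1S_N(\alpha;a,\cF(L))^2d\alpha\ll N^{\frac{1+2\theta}3+\eps}L\sum_{n\le N}|a_n|^2.
\]
\end{proposition}

\begin{proof}
If $L>N^{2(1-\theta)/3}$, the claim follows from the Cauchy--Schwarz inequality. So assume that $L\le N^{2(1-\theta)/3}$, and put
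\[
 R:=CN^{2(1-\theta)/3}
\]
with a large absolute constant $C$. By Lemma~\ref{lem_RM}, we again need only treat the complete sum.

Each relevant $n$ is uniquely of the form $mp$ with $p>N^{2/3}$. As before, we may restrict to $M/2<m\le M$ for one dyadic $M\le2N^{1/3}$. Let $S(f,\alpha)$ be the resulting sum. It has the form considered in Lemma~\ref{lem_coset}, with
\[
 \Omega=\{(m,p):m\le M,\ p\le P\},\qquad P=2N/M,\qquad w(m,p)=\log p.
\]
Here $c(m,p)=a_{mp}$ if $m>M/2$, $p>N^{2/3}$, and $mp\le N$, while $c(m,p)=0$ otherwise. We have $D\ll N$ and $\sum|c|^2/w\ll\sum_{n\le N}|a_n|^2$.

\medskip
\textit{Step 1. Moduli coprime to $\ell$.}
Fix a prime $\ell\in(R,2R]$. Let $\cF_\ell$ consist of the functions $\chi(n)n^{it}$ in $\cF(L)$ with modulus coprime to $\ell$. For $f,g\in\cF_\ell$, the function $u=f\overline g$ has the form $\chi(n)n^{it}$, with $|t|\le2e^L$ and a modulus $q\le e^{2L}$ coprime to $\ell$. For $\ell\nmid h$ we have
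\begin{equation}\label{gauss}
 e\Big(\frac{hn}\ell\Big)=\mathbf 1_{\ell\mid n}
 +\frac1{\ell-1}\sum_{\psi\bmod\ell}\tau(\overline\psi)\psi(hn).
\end{equation}
We insert this into
\[
 \sum_{m\le M}\sum_{p\le P}u(mp)\,e\Big(\frac{hmp}\ell\Big)\log p.
\]
The term $\mathbf 1_{\ell\mid mp}$ contributes $\ll N/\ell+M\log\ell$. The principal character has Gauss sum $-1$ and contributes $\ll N/\ell$. Both bounds are $\ll N^{(1+2\theta)/3}$.

If $\psi$ is non-principal, then so is $\chi\psi$, because $(q,\ell)=1$. By Lemma~\ref{lem_primes},
\[
 \sum_{p\le P}u(p)\psi(p)\log p\ll P^\theta N^\eps L.
\]
By orthogonality,
\[
 \sum_{\psi\bmod\ell}\Big|\sum_{m\le M}u(m)\psi(m)\Big|^2\le(\ell+M)M.
\]
Using $|\tau(\overline\psi)|=\sqrt\ell$ and the Cauchy--Schwarz inequality, we see that the non-principal characters contribute
\[
 \ll P^\theta N^\eps L\big((\ell+M)M\big)^{1/2}
 \ll N^{\theta+\eps}L\big(\ell^{1/2}M^{\frac12-\theta}+M^{1-\theta}\big)
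 \ll N^{\frac{1+2\theta}3+\eps}L.
\]
In the last step we used that $\theta\ge\frac12$, and that both $\ell^{1/2}$ and $M^{1-\theta}$ are $\ll N^{(1-\theta)/3}$. Lemma~\ref{lem_coset} now gives
\begin{equation}\label{coprime}
 \int_0^1\sup_{f\in\cF_\ell}|S(f,\alpha)|^2d\alpha
 \ll N^{\frac{1+2\theta}3+\eps}L\sum_{n\le N}|a_n|^2.
\end{equation}

\medskip
\textit{Step 2. Averaging over $\ell$.}
Let $\mathcal P$ be the set of primes in $(R,2R]$, so that $|\mathcal P|\gg R/\log R$. A modulus $q\le e^L$ is divisible by at most $L/\log R\le R/(C\log R)$ of them. If $C$ is large enough, every $f\in\cF(L)$ therefore belongs to $\cF_\ell$ for at least half of the primes $\ell\in\mathcal P$. Hence, for every $\alpha$,
\[
 \sup_{f\in\cF(L)}|S(f,\alpha)|^2
 \le\frac2{|\mathcal P|}\sum_{\ell\in\mathcal P}\sup_{f\in\cF_\ell}|S(f,\alpha)|^2.
\]
Integrating and applying~\eqref{coprime} finishes the proof.
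\end{proof}

We end with the variant mentioned in the introduction, which is of use when $\theta<\frac34$. By Littlewood's argument and Perron's formula, a zero-free half-plane $\sigma>\theta$ gives
\[
 \sum_{n\le N}\chi(n)n^{it}\ll N^{\theta+\eps}\big(q(|t|+3)\big)^\eps\qquad(\chi\ne\chi_0).
\]
Take $\Omega=\{(1,n):n\le N\}$ and $w=1$ in the proof above. Then~\eqref{gauss} yields $E\ll N/\ell+\ell^{1/2}N^{\theta+\eps}e^{\eps L}$. So Proposition~\ref{prop_large} holds for all sequences $a$ if the factor $L$ is replaced by $e^{\eps L}$. The argument of Section~\ref{sec_strip} then bounds the left side of~\eqref{main_sum} by $O\big(x^{(2+\theta)/3+\eps}(q(|t|+3))^\eps\big)$ for almost all $\alpha$.

\end{document}
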